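\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Rational points on almost all covers of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational points on $100\%$ of the members of a large class of families of covers of elliptic curves: they are the specialisations of the points on the generic member. The result is unconditional, and the Mordell--Weil rank is allowed to reach or exceed the genus. In particular, when ordered by weighted height, $100\%$ of the genus $2$ bielliptic curves $y^2=x^6+ax^4+bx^2+c$ have exactly two rational points. We prove that the Mordell--Weil sieve succeeds on average, and we isolate the known points by a Faltings--Serre argument, which takes the place of quadratic Chabauty.
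\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $u=(u_1,\dots,u_s)$ and $t$ be independent variables, let $k=\Q(u)$, and let $X$ be a smooth, projective, geometrically integral curve over $k(t)$. Giving integer values to the variables produces a family of curves $X_{u,t}$ over $\Q$. We determine $X_{u,t}(\Q)$ for almost all $(u,t)$ when the following conditions hold:
\begin{enumerate}[label=(\roman*)]
\item\label{c1} $X$ has genus at least $2$;
\item\label{c2} there is a non-constant map $\varphi\colon X\to E_{k(t)}$, where $E$ is an elliptic curve over $k$ with $j(E)\notin\Q$;
\item\label{c3} $\varphi$ has no fixed part: in the Galois closure of $k(t)(X)$ over $k(E)(t)$, every element that is algebraic over $k(E)$ lies in $k(E)\overline{\Q}$.
\end{enumerate}
Thus the elliptic curve does not depend on $t$, while the cover does. For instance, all three conditions hold for the cyclic covers $w^n=f+t$, where $n\ge 2$ and $f\in k(E)$ is non-constant.

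By \ref{c1} and Faltings' theorem \cite{Fal}, each smooth fibre has finitely many rational points. One expects that, for almost all fibres, these are just the specialisations of the points of $X(k(t))$. For odd degree hyperelliptic curves, this expectation appears in work of Bhargava--Gross \cite{BG} and Poonen--Stoll \cite{PS}. By combining Selmer group averages with Chabauty's method, Poonen and Stoll confirmed it for a positive proportion of the curves of each genus $g\geq 3$, and their proportion tends to $1$ with $g$. There are analogous theorems of Shankar--Wang \cite{SW} in even degree and of Bhargava \cite{Bha} for curves with no marked point. In genus $2$, Romano--Thorne \cite{RT} obtained a positive proportion, and Alp\"oge \cite{Alp} bounded the average number of points. None of these results reaches density $1$ in a fixed genus, and Chabauty's method needs the rank to be small compared with the genus.

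The first curves to be treated by quadratic Chabauty, beyond that range, were genus $2$ bielliptic curves
\begin{equation}\label{eq:BD}
y^2=x^6+ax^4+bx^2+c
\end{equation}
with two elliptic quotients of rank $1$; this is due to Balakrishnan--Dogra \cite{BD}. Bianchi and Padurariu \cite{BP}, whose article is our starting point, simplified the method and computed the rational points on all rank $2$ genus $2$ bielliptic curves in the LMFDB. Such a computation has two parts. Quadratic Chabauty isolates the known rational points, and the Mordell--Weil sieve \cite{Sch,BrS} removes all other candidates. The first part requires a rank hypothesis. The success of the second is predicted by a heuristic of Poonen \cite{Poo}, but has to be observed one curve at a time.

We carry out both parts for almost all members of a family. Since $E_u(\Q)$ stays fixed as $t$ varies, the independence assumed in Poonen's heuristic can be supplied by the Chinese remainder theorem. We deduce in Section \ref{sec:sieve} that every rational point reduces into a known finite subscheme at most primes in a certain range. A sieve cannot go further, because it never discards the class of an actual point. In Section \ref{sec:isolation} we show that these congruences force an isogeny between two fibres of a Kodaira--Parshin family. The isogeny bounds the height of the point, and the congruences then become equalities. This step involves no Mordell--Weil group at all.

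To state the outcome, consider a sequence of boxes
\[
\{(u,t)\in\Z^{s+1} : |u_i|\le U_i,\ |t|\le T\}
\]
with $N=\max\{U_1,\dots,U_s,T\}\to\infty$, and put $L=\log\log N$. A property holds for \emph{almost all} parameters if the proportion of the box on which it fails tends to $0$. We call the sequence \emph{admissible} if there is $R\geq 1$, depending on the box, such that
\begin{equation}\label{eq:adm}
\log U_i\ge L^2,\qquad \log T\ge R^2L^{17},\qquad \rank E_u(\Q)\le R\ \text{ for almost all }u .
\end{equation}

\begin{thm}\label{thm:main}
Suppose that $X$ satisfies \ref{c1}--\ref{c3}. Then, in any admissible sequence of boxes, specialisation gives a bijection
\[
X(k(t))\longrightarrow X_{u,t}(\Q)
\]
for almost all $(u,t)$. The following sequences, indexed by $H\to\infty$, are admissible:
\begin{enumerate}[label=(\alph*)]
\item for $E\colon y^2=x^3+u_1x+u_2$, those with $U_1\asymp H^2$, $U_2\asymp H^3$, and every other side of the order of a fixed positive power of $H$;
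\item for arbitrary $E$, the one with $U_i=H$ and $T=\lceil\exp((\log H)^3)\rceil$.
\end{enumerate}
\end{thm}

For explicit families, ordered by their weighted heights, we obtain the following.

\begin{thm}\label{thm:explicit}
Let all parameters below be integers, and let $H\to\infty$.
\begin{enumerate}[label=(\alph*)]
\item Almost all curves \eqref{eq:BD} with $|a|\le H$, $|b|\le H^2$, $|c|\le H^3$ have exactly two rational points, namely the points at infinity $\infty^{\pm}$.
\item Almost all curves
\[
y^2=(x^2-t^2)^3+a(x^2-t^2)^2+b(x^2-t^2)+d^2
\]
with $|t|\le H$, $|a|\le H^2$, $|d|\le H^3$, $|b|\le H^4$ have exactly six rational points, namely $\infty^\pm$ and $(\pm t,\pm d)$. For almost all of them, both elliptic quotients have positive rank.
\item Fix $g\ge3$. Almost all genus $g$ curves
\[
y^2=(x^3+a_1x^2+a_2x+a_3)(x^{2g-2}+b_1x^{2g-3}+\dots+b_{2g-2})
\]
with $|a_i|,|b_i|\le H^i$ have the point at infinity as their only rational point.
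\end{enumerate}
\end{thm}

\begin{rmk}
For almost all curves in (b), the rank of each quotient of the Jacobian is at least its dimension, so Chabauty's condition fails. Part (c) shows that the method also reaches curves with no elliptic quotient: every hyperelliptic curve of genus $g$ over $\overline\Q$ has an equation of that shape.
\end{rmk}

\begin{rmk}
These are density statements. They do not give an algorithm that is guaranteed to find the rational points on every curve \eqref{eq:BD}. Nor do they settle the conjecture of \cite{BG,PS} itself, since a random polynomial has no cubic factor.
\end{rmk}

\subsection{Notation}
We set $z=\exp(L^2)$ and write $\cP$ for the set of primes in $(z,2z]$. Thus $\#\cP\sim z/\log z$, and $z$ eventually exceeds any fixed power of $\log N$. In particular, a non-zero integer of size $N^{O(1)}$ is divisible by only $o(z/\log z)$ primes.

The sides of our boxes are integers, and $N$ is always assumed large. Implied constants may depend on the family, but not on the box. A non-zero polynomial is non-zero at almost all parameters, and we discard such zero sets without comment. We fix an equation $y^2=x^3+A_2x^2+A_4x+A_6$ for $E$ with $A_i\in\Z[u]$, and denote its origin by $O$. A bar denotes reduction modulo a prime, and $\omega(n)$ is the number of prime factors of $n$.

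\section{The Mordell--Weil sieve on average}\label{sec:sieve}

In this section we assume the first two inequalities of \eqref{eq:adm}, and we put
\[
m=\lceil RL^{10}\rceil .
\]
Since $R^2\le\log T\le e^L$, we have $\log m\le L$.

A sieve is efficient when the orders $\#E_u(\F_p)$ have a small least common multiple. The usual way to arrange this is to select primes at which the order is smooth. We need information at almost every prime of $\cP$, so we work with a much weaker condition. For $p\in\cP$, call $j\in\F_p$ \emph{suitable} if the number of points of every elliptic curve over $\F_p$ with invariant $j$ has a prime factor in $[m,z^{1/20}]$. Call $p$ \emph{suitable} for a Weierstrass equation over $\Z$ if the equation has good reduction at $p$, with suitable $j$-invariant.

\begin{lemma}\label{lem:suitable}
For almost all $u$, all but $o(z/\log z)$ of the primes in $\cP$ are suitable for $E_u$.
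\end{lemma}

\begin{proof}
Fix $p\in\cP$. Give each isomorphism class of elliptic curves $C/\F_p$ the mass $1/(p\,\#\mathrm{Aut}(C))$; the total mass is $1$. By \cite[Theorem 1.1]{Howe}, if $n$ is a prime or a product of two distinct primes, then $n\mid\#C(\F_p)$ with probability $r(n)+O(n^2/\sqrt p)$. Here $r$ is multiplicative, and $1/\ell\le r(\ell)\le1/(\ell-1)$ for primes $\ell$.

Let $\nu(C)$ be the number of primes $\ell\in[m,z^{1/20}]$ dividing $\#C(\F_p)$, and let $\mu$ be the sum of $r(\ell)$ over all primes in this range. Mertens' theorem gives $\mu\ge\log L-O(1)$. The error terms above sum to $O(z^{-1/5})$ over all $\ell$ and all pairs $\ell\neq\ell'$, so the mean of $(\nu-\mu)^2$ is $O(\mu)$. Hence $\nu=0$ with probability $O(1/\mu)$. As $\#\mathrm{Aut}(C)\le6$, only $O(p/\log L)$ elements of $\F_p$ are unsuitable.

For large $p$, the rational function $j(E)$ is non-constant modulo $p$. It therefore takes each value $O(p^{s-1})$ times on $\F_p^s$, and the discriminant has $O(p^{s-1})$ zeros. Since $U_i\geq z$, each class in $\F_p^s$ contains a proportion at most $(2/p)^s$ of the $u$. So the mean number of unsuitable primes is $O(\#\cP/\log L)$, and Markov's inequality finishes the proof.
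\end{proof}

The next lemma finds a small common multiple inside any dense set of suitable primes. It is proved by the familiar device of sampling a random subgraph.

\begin{lemma}\label{lem:lcm}
Let $\eta>0$, and let $\Sigma\subseteq\cP$ have at least $\eta z/\log z$ elements. For $p\in\Sigma$, let $n_p\le3z$ be a positive integer with a divisor in $[m,z^{1/20}]$. Then there is a positive integer $M\le(6z)^m$ such that
\[
\#\{p\in\Sigma: n_p\mid M\}\ge\frac{\eta m^2}{3(\log z)^2}.
\]
\end{lemma}

\begin{proof}
Write $n_p=a_pb_p$ with $m\le a_p\le z^{1/20}$. For some $A=2^im\le z^{1/20}$, at least $\eta z/(\log z)^2$ primes of $\Sigma$ satisfy $A\le a_p<2A$. For these, $(a_p,b_p)$ lies in $I\times J$, where $I=\Z\cap[A,2A)$ and $J=\Z\cap[1,3z/A]$. Both sets have at least $m$ elements, and $\#I\cdot\#J\le3z$.

Choose $m$-element subsets $I'\subseteq I$ and $J'\subseteq J$ uniformly and independently. Each of these pairs lies in $I'\times J'$ with probability at least $m^2/(3z)$. Some choice therefore captures at least $\eta m^2/(3(\log z)^2)$ primes. Take $M=\prod_{a\in I'}a\prod_{b\in J'}b$.
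\end{proof}

We now describe the sieve. Let $C/\Q$ be an elliptic curve, and let $\mathcal Q\subseteq\cP$ be a set of primes that are suitable for it. Suppose that a subset $\Omega_p(Q)\subseteq\F_p$ is given for each $p\in\mathcal Q$ and each $Q\in C(\F_p)$, and fix $0<\kappa<1$. We say that $P\in C(\Q)$ \emph{survives at $t$} if $\bar t\in\Omega_p(\bar P)$ for all $p\in\mathcal Q$. We say that $p\in\mathcal Q$ is \emph{restrictive} for $P$ if $\#\Omega_p(\bar P)\le\kappa p$.

\begin{prop}\label{prop:sieve}
Let $\eta>0$, and suppose that $\rank C(\Q)\le R$ and that $N$ is large in terms of $\kappa$ and $\eta$. Then, outside a proportion at most $e^{-m}$ of the integers $t\in[-T,T]$, every $P\in C(\Q)$ that survives at $t$ has fewer than $\eta z/\log z$ restrictive primes.
\end{prop}

\begin{proof}
Put $n_p=\#C(\F_p)\le 3z$ and $n=\lfloor m^2/L^6\rfloor$. If $n_p\mid M$, then the reduction of $P$ modulo $p$ depends only on its class in $C(\Q)/MC(\Q)$. Call a pair $(M,\alpha)$, with $M\le(6z)^m$ and $\alpha\in C(\Q)/MC(\Q)$, a \emph{test} if at least $n$ primes $p\in\mathcal Q$ satisfy $n_p\mid M$ and are restrictive for $\alpha$. For each test, select $n$ such primes. None of this depends on $t$.

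Since $\#C(\Q)/MC(\Q)\le M^{R+2}$, the number of tests is at most
\[
(6z)^{m(R+3)}\le\exp(8m^2/L^8)=e^{o(n)}.
\]
The product of the primes selected for a test is at most $T$, because $n\log(2z)\le8R^2L^{16}\le\log T$. By the Chinese remainder theorem, the proportion of $t\in[-T,T]$ with $\bar t\in\Omega_p(\bar\alpha)$ at all these primes is at most $2\kappa^n$. So the proportion of $t$ for which this happens for some test is at most $2\kappa^ne^{o(n)}\le e^{-m}$.

Now let $P$ survive at $t$ and have at least $\eta z/\log z$ restrictive primes. Apply Lemma \ref{lem:lcm} to these primes. Since $\eta m^2/(3L^4)\ge n$, we obtain $M$ such that $(M,P\bmod MC(\Q))$ is a test. Hence $t$ is one of the integers just counted.
\end{proof}

\begin{rmk}
The proposition treats all points of $C(\Q)$ at once, whatever their height. It uses no information about the generators of $C(\Q)$ other than their number.
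\end{rmk}

\section{Isolating the known points}\label{sec:isolation}

\subsection{Preliminaries}
This section applies to any family of curves of genus at least $2$, and to any sequence of boxes whose sides all tend to infinity. We write $b=(u,t)$. Let $\Delta\in\Z[b]$ be non-zero, let $S=\Spec\Z[b,1/\Delta]$, and let $\cX\to S$ be a smooth projective family of geometrically connected curves of genus at least $2$. Let $Z\subset\cX$ be a non-empty closed subscheme which is finite and \'etale over $S$.

If $b$ is an integer vector with $\Delta(b)\ne0$, then each $\xi\in\cX_b(\Q)$ extends to a point over $\Z[1/\Delta(b)]$. In particular, it has a reduction at every prime $p\nmid\Delta(b)$.

\begin{prop}\label{prop:isolation}
Let $K_0$ be a number field. There is $\eta>0$ such that the following holds for almost all $b$. Let $\xi\in\cX_b(\Q)$, and suppose that $\bar\xi\in Z(\F_p)$ for all but at most $\eta z/\log z$ of the primes $p\in\cP$ that split completely in $K_0$ and do not divide $\Delta(b)$. Then $\xi\in Z_b(\Q)$.
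\end{prop}

We may replace $\Delta$ by a non-zero multiple in the course of the proof.

\begin{rmk}
No bound on the height of $\xi$ is assumed, and only finitely many primes are used. Stoll \cite[Theorem 8.2]{Sto} proved a related statement for adelic points that lie in a finite subscheme at a density $1$ set of places. The Galois representations that we use are those of Faltings \cite{Fal} and Lawrence--Venkatesh \cite{LV}. See also Porowski \cite{Por} on separating points and Selmer sections by means of families of curves.
\end{rmk}

The sides of our boxes may have very different lengths, so we need the following elementary estimate.

\begin{lemma}\label{lem:div}
There are $0<\delta\le1$ and a non-zero $\Delta^*\in\Z[b]$ such that, uniformly in the box and in the squarefree integer $q\geq1$, the proportion of $b$ with $\Delta^*(b)\ne0$ and $q\mid\Delta(b)$ is $O(q^{-\delta})$.
\end{lemma}

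\begin{proof}
There are finitely many orderings of the sides, so we may assume that the variables $b_1,\dots,b_n$ have sides $B_1\le\dots\le B_n$. We induct on $n$. If $\Delta$ is constant, then $q\le|\Delta|$ and the claim is clear. We may therefore assume that $\Delta$ involves $b_n$. Let $c\in\Z[b_1,\dots,b_{n-1}]$ be its leading coefficient in $b_n$, and let $e$ be its total degree. Let $c^*$ and $\delta'$ be given by induction for $c$, and put $\Delta^*=\Delta c^*$.

If any $b$ is counted, then $q\ll B_n^e$. By induction, those with $\gcd(q,c(b))>q^{1/2}$ have proportion $O(2^{\omega(q)}q^{-\delta'/2})$. For the others, fix $b_1,\dots,b_{n-1}$. Then $b_n$ lies in at most $e^{\omega(q)}$ classes modulo $q/\gcd(q,c(b))\ge q^{1/2}$. This gives a proportion at most
\[
e^{\omega(q)}(q^{-1/2}+B_n^{-1})\ll e^{\omega(q)}(q^{-1/2}+q^{-1/e}).
\]
The lemma follows, since $\omega(q)=o(\log q)$.
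\end{proof}

\subsection{Frobenius elements at small primes}
We use the averaged Chebotarev theorem of Lemke Oliver and Smith \cite[\S1.2]{LOS}, in the following form. Write $d_M$ for the absolute discriminant of a number field $M$, and fix $D\ge2$ and $0<\epsilon<1$. Among the non-trivial Galois extensions of $\Q$ of degree at most $D$, there is a set of \emph{bad} fields, containing $O(Y^{2\epsilon})$ fields with $d_M\le Y$, with this property. If $M$ is not bad and $\chi$ is a faithful irreducible character of $\Gal(M/\Q)$, then
\begin{equation}\label{eq:LOS}
\Bigl|\sum_{p\le Y}\chi(\mathrm{Frob}_p)\Bigr|\le\frac{Y}{\log Y}\exp(-c\sqrt{\log Y})
\quad\text{for } Y\ge(\log d_M)^{2+D/(2\epsilon)} .
\end{equation}
The sum is over unramified primes, and $c>0$ depends only on $D$ and $\epsilon$.

\begin{lemma}\label{lem:cheb}
Fix $D\ge2$. For almost all $b$, every Galois extension $M/\Q$ of degree at most $D$ that is unramified outside $\Delta(b)$ has the following property: each conjugacy class of $\Gal(M/\Q)$ is the Frobenius class of at least $z/(2D\log z)$ primes $p\in\cP$ not dividing $\Delta(b)$.
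\end{lemma}

\begin{proof}
Take $\delta$ from Lemma \ref{lem:div} and put $\epsilon=\delta/(4D)$. Let $q_M$ be the product of the primes that ramify in $M$. Then $d_M\le(Dq_M)^D$ by \cite[Proposition 6]{Ser81}, so
\[
\sum_{M\text{ bad}}q_M^{-\delta}\ll\sum_{M\text{ bad}}d_M^{-4\epsilon}<\infty .
\]
Let $\tau>0$. By Lemma \ref{lem:div}, there is a finite set $\mathcal F$ of fields, independent of the box, such that outside a proportion $\tau+o(1)$ of the $b$, every bad field unramified outside $\Delta(b)$ belongs to $\mathcal F$.

Take such a $b$, a field $M$ as in the statement, and a non-trivial irreducible character $\chi$ of $\Gal(M/\Q)$. Then $\chi$ is a faithful character of $\Gal(M'/\Q)$ for some subfield $M'$, and $\log d_{M'}\ll\log N$. We have
\[
\sum_{p\in\cP}\chi(\mathrm{Frob}_p)=o(z/\log z),
\]
uniformly in $b$, $M$ and $\chi$. Indeed, this follows from \eqref{eq:LOS} if $M'$ is not bad, and from the classical Chebotarev theorem if $M'\in\mathcal F$. By orthogonality, each class occurs for at least $(1/D-o(1))z/\log z$ primes of $\cP$. Only $o(z/\log z)$ of these divide $\Delta(b)$. Since $\tau$ was arbitrary, the lemma follows.
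\end{proof}

\subsection{The Kodaira--Parshin family}
By the Kodaira--Parshin construction \cite{MD}, some connected finite \'etale cover of the generic fibre of $\cX$ carries a non-isotrivial smooth proper family of curves of genus at least $2$. We take its relative Jacobian and spread out. After enlarging $\Delta$, we obtain a finite \'etale cover $\cX'\to\cX$ and a principally polarised abelian scheme $A\to\cX'$, of relative dimension $n$, say.

Let $\mathsf A_n$ be the coarse moduli space of principally polarised abelian varieties of dimension $n$ over $\Q$. By Torelli's theorem, the moduli map is non-constant on the generic fibre of $\cX'\to S$. After enlarging $\Delta$ again, we may thus assume that
\begin{equation}\label{eq:moduli}
\cX'_\Q\longrightarrow S_\Q\times\mathsf A_n
\end{equation}
is quasi-finite. We also arrange that $2d_{K_0}\mid\Delta$. Let $Z'\subset\cX'$ be the preimage of $Z$.

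Fix projective embeddings of these varieties, and write $h$ for the resulting absolute logarithmic heights. Let $h_F$ be the stable Faltings height. We use three standard facts.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} A morphism $f$ of quasi-projective varieties satisfies $h(f(v))\ll1+h(v)$ on algebraic points. If $f$ is quasi-finite, then also $h(v)\ll1+h(f(v))$. (On each piece of a suitable stratification, the coordinates of $v$ satisfy monic equations whose coefficients are rational functions of $f(v)$.)
\item\label{H2} A principally polarised abelian variety $B/\overline\Q$ of dimension $n$, with moduli point $[B]$, satisfies $1+h([B])\asymp\max\{1,h_F(B)\}$; see \cite[\S3]{Fal} and \cite{Paz}.
\item\label{H3} Let two such varieties $B,B'$ be defined over a number field of bounded degree and be isogenous over $\overline\Q$. By Masser--W\"ustholz \cite{MW}, there is an isogeny $B\to B'$ whose degree is bounded by a fixed polynomial in $\max\{1,h_F(B)\}$. An isogeny changes $h_F$ by at most half the logarithm of its degree, so $h_F(B')\ll\max\{1,h_F(B)\}$.
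\end{enumerate}

\begin{lemma}\label{lem:height}
Let $b$ be in the box, with $\Delta(b)\neq0$. Let $\xi'\in\cX'_b(\overline\Q)$ lie over $\xi\in\cX_b(\Q)$. If $A_{\xi'}$ is isogenous over $\overline\Q$ to $A_\zeta$ for some $\zeta\in Z'_b(\overline\Q)$, then $h(\xi)\ll\log N$.
\end{lemma}

\begin{proof}
As $Z'\to S$ is finite, \ref{H1} gives $h(\zeta)\ll\log N$. Hence $h_F(A_\zeta)\ll\log N$ by \ref{H1} and \ref{H2}. The points $\xi'$ and $\zeta$ have bounded degree, so $h_F(A_{\xi'})\ll\log N$ by \ref{H3}. Now apply \ref{H2}, and then apply \ref{H1} to \eqref{eq:moduli} and to $\cX'\to\cX$.
\end{proof}

\subsection{From congruences to equality}

\begin{proof}[Proof of Proposition \ref{prop:isolation}]
Let $\Delta(b)\neq0$ and $\xi\in\cX_b(\Q)$. Let $K$ be the smallest Galois extension of $\Q$ that contains $K_0$ and splits both $Z'_b$ and the fibre of $\cX'$ over $\xi$. These two schemes are finite \'etale over $\Z[1/\Delta(b)]$, so $K$ has bounded degree and is unramified outside $\Delta(b)$. Choose $\xi'\in\cX'(K)$ over $\xi$, and write $Z'_b(K)=\{\zeta_1,\dots,\zeta_r\}$.

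Let $\chi_0,\chi_1,\dots,\chi_r$ be the characters of $G_K=\Gal(\overline\Q/K)$ on the $2$-adic Tate modules of $A_{\xi'},A_{\zeta_1},\dots,A_{\zeta_r}$. Expanding the product, we can write
\[
\Psi:=\prod_{i=1}^r(\chi_0-\chi_i)=\tr\rho^+-\tr\rho^-,
\]
where $\rho^\pm$ are direct sums of tensor products of these Tate modules. They have bounded rank and are unramified outside $\Delta(b)$.

We follow the proof of \cite[Satz 5]{Fal}. Let $\Lambda$ be the $\Z_2$-algebra spanned by the image of $\rho^+\oplus\rho^-$. It is free of bounded rank, and $\Psi$ is the restriction of a linear form on $\Lambda$. Let $M$ be the normal closure over $\Q$ of the extension of $K$ cut out by $G_K\to(\Lambda/2\Lambda)^\times$. Then $M$ is unramified outside $\Delta(b)$, and $[M:\Q]\le D$ for a constant $D\geq2$ independent of $b$ and $\xi$.

Put $\eta=1/(4D)$. Assume that $b$ satisfies the conclusion of Lemma \ref{lem:cheb}, a condition which does not involve $\xi$, and that $\xi$ satisfies the hypothesis of the proposition. Let $\sigma\in\Gal(M/K)$. The primes whose Frobenius class contains $\sigma$ split completely in $K$, and hence in $K_0$. At least $z/(4D\log z)$ of those in $\cP$ therefore satisfy $p\nmid\Delta(b)$ and $\bar\xi\in Z(\F_p)$.

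Choose one of them, and a Frobenius element $\gamma_\sigma\in G_K$ lifting $\sigma$, at a prime $\mathfrak p\mid p$ of $K$. The reduction of $\xi'$ at $\mathfrak p$ lies in $Z'$. As $Z'_b$ is \'etale and split by $K$, this reduction equals that of some $\zeta_i$. Thus $A_{\xi'}$ and $A_{\zeta_i}$ have the same reduction at $\mathfrak p$, and $\Psi(\gamma_\sigma)=0$. The images of the $\gamma_\sigma$ span $\Lambda/2\Lambda$, so they span $\Lambda$ by Nakayama's lemma. Hence $\Psi$ vanishes on all of $G_K$.

Let $\mathbf G$ be the Zariski closure of the image of $G_K$ acting on the sum of the $r+1$ rational Tate modules. Then $\Psi$ vanishes on $\mathbf G$. The identity component of $\mathbf G$ is irreducible, so one factor $\chi_0-\chi_i$ vanishes on it. Thus $\chi_0=\chi_i$ on an open subgroup of $G_K$. By Faltings' semisimplicity and isogeny theorems \cite{Fal}, the varieties $A_{\xi'}$ and $A_{\zeta_i}$ are isogenous over $\overline\Q$. Lemma \ref{lem:height} gives $h(\xi)\ll\log N$.

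Finally, embed $\cX$ in a projective space over $S$, and choose finitely many forms with coefficients in $\Z[b]$ that define $Z$. Evaluate them at coprime integer coordinates of $\xi$. The results are integers of size $N^{O(1)}$, each divisible by at least $z/(4D\log z)$ primes. They are therefore zero, and $\xi\in Z_b(\Q)$.
\end{proof}

\section{Rational points in families}

We prove Theorem \ref{thm:main} in three steps. In \S\ref{step1} we turn \ref{c3} into local conditions on $t$, in \S\ref{step2} we run the sieve, and in \S\ref{step3} we identify the points that remain. The last two subsections contain the proof of Theorem \ref{thm:explicit}.

\subsection{Step 1: The local conditions}\label{step1}
Let $F_0=k(E)$ and $F=k(t)(X)$, and let $\tilde F$ be the Galois closure of $F/F_0(t)$. By \ref{c1}, we have $d=\deg\varphi\ge2$. By \ref{c3}, the algebraic closure of $F_0$ in $\tilde F$ is $F_0K_0$ for some number field $K_0$. Since $X$ is geometrically integral, $F$ contains no irrational algebraic number, so $F_0$ is algebraically closed in $F$.

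Let $\mathcal R\subset F_0K_0$ be the ring generated by $u,x,y$ and the integers of $K_0$. It is finite and free over $\Z[u,x]$. Choose primitive elements $\theta$ for $F/F_0(t)$ and $\tilde\theta$ for $\tilde F/F_0K_0(t)$. After scaling, their monic minimal polynomials $G$ and $\tilde G$, in a variable $Y$, have coefficients in $\Z[u,x,y,t]$ and $\mathcal R[t]$, respectively. By the previous paragraph, both are absolutely irreducible as polynomials in $(t,Y)$. There is also a non-zero multiple $\gamma\in\mathcal R[t]$ of the discriminant of $G$ such that all roots of $G$ lie in $\mathcal R[t,1/\gamma][\tilde\theta]$.

By the Bertini--Noether theorem \cite[Proposition 9.4.3]{FJ}, there is a non-zero $\beta\in\mathcal R$ with the following property. Under any homomorphism from $\mathcal R$ to a field that does not kill $\beta$, the polynomials $G$ and $\tilde G$ stay absolutely irreducible, and $\gamma$ stays non-zero. Replacing $\beta$ by its norm, we may take $\beta\in\Z[u,x]$. Put $\kappa=1-1/(2\cdot d!)$.

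\begin{lemma}\label{lem:local}
Let $p$ be a large prime that splits completely in $K_0$. Let $u\in\F_p^s$, and let $Q=(x,y)$ be an affine point of $E_u(\F_p)$ with $\beta(u,x)\ne0$. Then $G(u,Q,t,Y)$ has a root $Y\in\F_p$ for at most $\kappa p$ values $t\in\F_p$.
\end{lemma}

\begin{proof}
The pair $(u,Q)$ and a prime of $K_0$ above $p$ define a homomorphism $\mathcal R\to\F_p$. By Weil's theorem, each of the specialised plane curves $G=0$ and $\tilde G=0$ has $p+O(\sqrt p)$ points. For at least $p/d!-O(\sqrt p)$ values of $t$, the polynomial $\tilde G$ thus has a root and $\gamma(t)\ne0$. For these $t$, the polynomial $G$ has $d\ge2$ distinct roots. Comparing with the number of points on $G=0$, we see that $G$ has a root for at most $p-p/d!+O(\sqrt p)$ values of $t$.
\end{proof}

\subsection{Step 2: The sieve}\label{step2}
Spread out $X$ and $\varphi$ to a smooth projective family $\cX\to S=\Spec\Z[u,t,1/\Delta]$ and a finite map $\varphi\colon\cX\to E_S$. Let $Z$ be the reduced preimage of the union of the zero section and the locus $\beta(u,x)=0$. After enlarging $\Delta$, the scheme $Z$ is finite \'etale over $S$, and $\theta$ is regular away from $\varphi^{-1}(O)$. Let $\eta$ be given by Proposition \ref{prop:isolation} for $\cX$, $Z$ and $K_0$.

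By \eqref{eq:adm} and Lemma \ref{lem:suitable}, we may restrict to those $u$ for which $E_u$ has rank at most $R$ and at most $\eta z/(2\log z)$ unsuitable primes in $\cP$. Fix such a $u$. Let $\mathcal Q$ be the set of suitable primes that split completely in $K_0$. For $Q\in E_u(\F_p)$ affine with $\beta(u,x(Q))\ne0$, let $\Omega_p(Q)$ be the set of $t$ counted in Lemma \ref{lem:local}. For all other $Q$, let $\Omega_p(Q)=\F_p$.

Let $\Delta(u,t)\ne0$, let $\xi\in X_{u,t}(\Q)$, and put $P=\varphi(\xi)$. If $P$ has affine reduction at $p$, then $\theta(\xi)$ is a rational root of the monic $p$-integral polynomial $G(u,P,t,Y)$, and it reduces to a root in $\F_p$. Hence $P$ survives at $t$.

Apply Proposition \ref{prop:sieve} with $\eta/2$. Outside a proportion $e^{-m}$ of the $t$, every such $P$ has fewer than $\eta z/(2\log z)$ restrictive primes. If $p\in\mathcal Q$ is not restrictive and $p\nmid\Delta(u,t)$, then $\bar\xi\in Z(\F_p)$ by Lemma \ref{lem:local}. So, for almost all $(u,t)$, every $\xi\in X_{u,t}(\Q)$ satisfies the hypothesis of Proposition \ref{prop:isolation}.

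\subsection{Step 3: The remaining points}\label{step3}
Proposition \ref{prop:isolation} now gives $X_{u,t}(\Q)=Z_{u,t}(\Q)$ for almost all $(u,t)$. Consider the connected components of $Z_\Q$ that have degree at least $2$ over $S_\Q$. The images of their rational points form a thin set. By \cite[Theorem 3.6.2]{SerTGT}, there is $c<1$ such that this set occupies a proportion at most $c$ of the residue classes modulo each of infinitely many primes. Since all sides of our boxes tend to infinity, almost all $(u,t)$ avoid it.

The other components are disjoint sections $\sigma_1,\dots,\sigma_\nu$. Thus, for almost all $(u,t)$, the set $X_{u,t}(\Q)$ consists of the $\nu$ distinct points $\sigma_i(u,t)$. Any point of $X(k(t))$ then agrees with some $\sigma_i$ on a Zariski dense set of parameters, and so equals it. This proves the first assertion of Theorem \ref{thm:main}.

It remains to check admissibility. In case (a), the average size of $\Sel_2(E_u)$ is bounded, by Bhargava--Shankar \cite{BhS}; see \cite[Theorem 1.1(a)]{BH} for the statement including non-minimal equations. So $R=L$ satisfies \eqref{eq:adm}. In case (b), $2$-descent bounds the rank of $E_u$ by $O(1+\omega(\disc E_u)+\log h_u)$, where $h_u$ is the class number of $\Q(E_u[2])$. By Minkowski's bound, $h_u\le H^{O(1)}$. So we may take $R\asymp\log H$, and \eqref{eq:adm} holds because $L\asymp\log\log H$. \qed

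\subsection{Genus 2 bielliptic curves}\label{genus2}

\begin{proof}[Proof of Theorem \ref{thm:explicit}(a)]
Put $w=3x$, $v=27y$ and
\begin{equation}\label{eq:subst}
t=3a,\qquad u_1=81b-27a^2,\qquad u_2=729c-243ab+54a^3 .
\end{equation}
Then \eqref{eq:BD} becomes
\[
X\colon v^2=(w^2+t)^3+u_1(w^2+t)+u_2 .
\]
The map $(a,b,c)\mapsto(u_1,u_2,t)$ is injective. It sends our box onto a positive proportion of the box with sides $108H^2$, $1026H^3$ and $3H$, which is admissible.

The curve $X$ is the double cover $w^2=x-t$ of $E\colon v^2=x^3+u_1x+u_2$. It satisfies \ref{c3}, because $x-t$ is not a square in $\overline{k(E)}(t)$. We have $E(k(t))=E(k)$, and $x_0-t$ is not a square in $k(t)$ for any $x_0\in k$. Hence $X(k(t))=\{\infty^\pm\}$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}(b)]
Take $u=(a,b,d)$. The curve is the double cover $x^2=w+t^2$ of
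\[
E\colon y^2=w^3+aw^2+bw+d^2,
\]
and \ref{c1}--\ref{c3} hold as before. Replacing $y$ by $y+d$ puts $E$ in the family $y^2+a_3y=w^3+a_2w^2+a_4w$, with $a_3=2d$. In that family, the average size of the $2$-Selmer group over $|a_i|\le H^i$ is bounded \cite[Theorem 1.1(c)]{BH}. So our boxes are admissible with $R=L$. For $w_0\in k$, the polynomial $w_0+t^2$ is a square only when $w_0=0$. Hence $X(k(t))$ consists of the six listed points, and Theorem \ref{thm:main} applies.

For the ranks, write the curve as $y^2=x^6+a'x^4+b'x^2+c'$. Its second elliptic quotient is $y^2=w^3+b'w^2+a'c'w+c'^2$, which has the point $(0,c')$, while $E$ has the point $(0,d)$. Each of these pairs specialises to the point $(0,1)$ on $y^2=w^3+w+1$: take $(t,a,b,d)=(0,1,0,1)$ and $(0,0,1,1)$, respectively. That point has infinite order, since its double $(1/4,-9/8)$ is not integral. So both points have infinite order generically. By Mazur's bound on rational torsion, they have infinite order for all integer parameters outside a hypersurface.
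\end{proof}

\subsection{Hyperelliptic curves with a cubic factor}
Here the rational points are controlled by several twists of one elliptic curve. We choose the variable $t$ so that the set of twists does not depend on it.

\begin{proof}[Proof of Theorem \ref{thm:explicit}(c)]
Write the curve as $y^2=f_1(x)f_2(x)$, with $f_1$ the cubic. Divide with remainder: $f_2=qf_1+r$, where $q$ is monic of degree $2g-5\ge1$ and $\deg r\le2$. Let $t=q(0)$, and let $u$ consist of the other free coefficients of $f_1$, $q$ and $r$. This change of variables is a weighted homogeneous bijection on integer points. It sends our box onto a positive proportion of a box whose sides are of the order of fixed positive powers of $H$, and we work in the latter with $R=L^3$. We have $f_2=f_0+tf_1$, where $f_0$ depends only on $u$. So does the resultant $\varrho=\Res(f_1,f_2)$.

Let $(x,y)$ be a rational point with $f_1(x)\ne0$, and write $f_1(x)=dv^2$ with $d\in\Z$ squarefree. We claim that $d\mid\varrho$. If $\ord_p(x)<0$, then $\ord_pf_2(x)$ is even, and hence so is $\ord_pf_1(x)$. If $\ord_p(x)\ge0$ and $p\nmid\varrho$, then one of $f_1(x)$ and $f_2(x)$ is a $p$-adic unit, and again $\ord_pf_1(x)$ is even. This proves the claim. Thus $P=(x,v)$ is a rational point on one of the curves
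\[
E^{(d)}\colon dv^2=f_1(x),\qquad d\mid\varrho,
\]
and $d(f_0(x)+tf_1(x))=(y/v)^2$.

The mean of $\omega(2\varrho\disc f_1)$ is $O(L)$: each prime $p\le H$ divides this integer for a proportion $O(1/p)$ of the $u$, and it has $O(1)$ larger prime factors. So $\omega(2\varrho\disc f_1)\le L^2$ for almost all $u$. By \cite{BhS} and the substitution \eqref{eq:subst}, we also have $\dim\Sel_2(E^{(1)})\le L$ for almost all $u$. The $2$-Selmer groups of $E^{(1)}$ and $E^{(d)}$ lie in the same cohomology group. Their local conditions agree away from infinity and the primes dividing $2\varrho\disc f_1$, and each local cohomology group has bounded dimension. Therefore, for almost all $u$, there are at most $2^R$ values of $d$, and every $E^{(d)}$ has rank $O(L^2)\le R$.

For each $d$, let $\mathcal Q$ consist of the primes $p\nmid d$ that are suitable for $E^{(1)}$. They are suitable for $E^{(d)}$ too. For $Q=(x,v)\in E^{(d)}(\F_p)$ with $v\ne0$, let $\Omega_p(Q)$ be the set of $t$ for which $d(f_0(x)+tf_1(x))$ is a square in $\F_p$. It has $(p+1)/2$ elements. For all other $Q$, let $\Omega_p(Q)=\F_p$. The point $P$ survives at $t$.

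Spread out the family, and let $Z$ be the union of the point at infinity and the Weierstrass points with $f_1(x)=0$. Take $\eta$ from Proposition \ref{prop:isolation}, with $K_0=\Q$. Apply Proposition \ref{prop:sieve} to every $E^{(d)}$, with $\kappa=2/3$ and $\eta/2$. In total, this excludes a proportion at most $2^Re^{-m}=o(1)$ of the $t$. By Lemma \ref{lem:suitable}, it follows as in \S\ref{step2} that, for almost all $(u,t)$, every rational point satisfies the hypothesis of Proposition \ref{prop:isolation}, and hence lies in $Z$. Finally, $f_1$ is irreducible for almost all $u$, so the only rational point of $Z$ is the point at infinity.
\end{proof}

\end{document}
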